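\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Spectral Degeneracies and QUE]{Spectral Degeneracies, Large Deviations, and Quantum Unique Ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

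\begin{abstract}
We prove Quantum Unique Ergodicity for arbitrary Laplace eigenfunctions on the compact surfaces attached to maximal quaternion orders over $\Q$, along any sequence of eigenvalues $\lambda$ of multiplicity $\lambda^{o(1)}$. The eigenfunctions need not be eigenfunctions of any Hecke operator. On these surfaces the Rudnick--Sarnak conjecture therefore follows from the multiplicity bound conjectured by Iwaniec and Sarnak. For multiplicities up to $\lambda^\delta$, we obtain an entropy bound that tends to the maximal value as $\delta\to0$.

Both results come from an exponential large deviation estimate for the geodesic flow, which holds uniformly for the mass of every Hecke eigenfunction. The proof does not use Lindenstrauss' measure classification theorem.
\end{abstract}

\maketitle

\section{Introduction}

Rudnick and Sarnak \cite{RS} conjectured that on a compact manifold of negative curvature, every sequence of Laplace eigenfunctions with eigenvalue tending to infinity equidistributes. This is the Quantum Unique Ergodicity (QUE) Conjecture. Its analogue for quantized cat maps is false \cite{FNDB}, and the counterexamples lie in eigenspaces of nearly the largest possible dimension. It is therefore believed that a failure of QUE requires a highly degenerate spectrum (see \cite{Sar, BL, Br}). For cat maps there are theorems to this effect \cite{KR, Bou}. Here we prove such a theorem for compact arithmetic surfaces.

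On these surfaces, Lindenstrauss \cite{Lin} proved QUE for joint eigenfunctions of the Laplacian and the Hecke operators, using the entropy bound of \cite{BoL}; for other spaces see e.g.\ \cite{SV, SS}. Brooks and Lindenstrauss \cite{BL} showed that it is enough to have an approximate eigenfunction of the Laplacian and of one Hecke operator. A general Laplace eigenfunction, however, is a sum of Hecke eigenfunctions whose Hecke eigenvalues are unrelated. If the number of summands stays bounded, then by \cite{Lin} any limit measure has bounded density, and so is uniform by ergodicity. This argument gives nothing once the number of summands grows at a prescribed rate, and the conjecture is open for these surfaces (see \cite{Dy} and \cite[\S4.1]{Non}). What is known for all eigenfunctions is that the limit measures have at least half of the maximal entropy \cite{Anan, AN} and have full support \cite{DJ}.

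We work in the setting of \cite{BL}. Let $\cO$ be a maximal order in an indefinite quaternion division algebra over $\Q$ of discriminant $\fd$, and let $\cO(n)$ be the set of its elements of norm $n$. We regard elements of positive norm as elements of $G=\PSL_2(\R)$. The image $\Gamma$ of $\cO(1)$ is a cocompact lattice, and $X=\Gamma\backslash G$ is the unit cotangent bundle of $M=\Gamma\backslash\mathbb{H}$. We write $\vol$ for the Liouville probability measure on $X$, and $x\mapsto xa(t)$ for the geodesic flow. The entropy $h(\mu)$ of an invariant probability measure is at most $1$, with equality only for $\mu=\vol$.

For $n$ prime to $\fd$, the Hecke operator $T_n$ on $L^2(X)$ is
$$T_nf(\Gamma g)=\frac1{\sqrt n}\sum_{\alpha\in\cO(1)\backslash\cO(n)}f(\Gamma\alpha g).$$
A {\bf Hecke eigenfunction} is a joint eigenfunction of all these operators. For a unit vector $\Phi\in L^2(X)$ we put $\mu_\Phi=|\Phi|^2d\vol$.

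Let $S_\omega(r)\subset L^2(M)$ be spanned by the Laplace eigenfunctions of eigenvalue $\frac14+t^2$ with $|t-r|\leq\omega$. We allow $\omega=0$, in which case this is a single eigenspace, whose dimension we denote by $m(r)$. A unit vector $\phi\in S_\omega(r)$ has a {\bf microlocal lift}, which is a probability measure on $X$ (see Section~\ref{lifts}). Weak-* limits of such lifts, as $r\to\infty$ and $\omega\to0$, are called {\bf quantum limits}. They are invariant under the geodesic flow.

\begin{Definition}
The {\bf Hecke rank} $d(\phi)$ of $\phi\in S_\omega(r)$ is the least number of Hecke eigenfunctions whose sum is $\phi$.
\end{Definition}

A Laplace eigenfunction of parameter $r$ has $d(\phi)\leq m(r)$. Our main result is the following.

\begin{Theorem}\label{main}
For every $\epsilon>0$ there is a $\delta>0$, depending only on $\epsilon$, with the following property. Let $\phi_j\in S_{\omega_j}(r_j)$ be unit vectors with $r_j\to\infty$, and suppose that
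$$d(\phi_j)\leq r_j^{\delta}\qquad\text{and}\qquad\omega_j\log(2d(\phi_j))\to0.$$
Then every quantum limit $\mu$ of $\{\phi_j\}$ has entropy $h(\mu)\geq1-\epsilon$.
\end{Theorem}

Since $\vol$ is the only invariant measure of entropy $1$, this implies:

\begin{Corollary}\label{QUE}
Let $\phi_j\in S_{\omega_j}(r_j)$ be unit vectors with $r_j\to\infty$. If $d(\phi_j)=r_j^{o(1)}$ and $\omega_j\log(2d(\phi_j))\to0$, then the microlocal lifts of the $\phi_j$ converge to Liouville measure.
\end{Corollary}

\begin{Corollary}\label{multiplicity}
Let $\phi_j$ be any normalized Laplace eigenfunctions on $M$, with $r_j\to\infty$, whose microlocal lifts converge to a measure $\mu\neq\vol$. Then $m(r_j)>r_j^\delta$ for all large $j$, where $\delta>0$ depends only on $h(\mu)$. In particular, if $m(r)=r^{o(1)}$, then the QUE Conjecture holds for $M$.
\end{Corollary}

The bound $m(r)=r^{o(1)}$ is a conjecture of Iwaniec and Sarnak \cite{IS}. It is a consequence of their conjecture that $\|\phi\|_\infty\leq r^{o(1)}\|\phi\|_2$ for all Laplace eigenfunctions, because a space of dimension $m$ contains a unit vector of sup norm at least $\sqrt m$. So on $M$ the sup norm conjecture implies the QUE Conjecture.

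Corollary~\ref{QUE} has content even if the spectrum of $M$ is simple. For $C$ large, a window of width $\omega=C/\log r$ contains on the order of $r/\log r$ Hecke eigenfunctions \cite{Ber}. We may choose any $r^{o(1)}$ of them, with any coefficients, and the sum will equidistribute. Some bound on the number of terms is needed, since Brooks \cite{Br} has constructed quasimodes of this width that put positive mass on a closed geodesic.

A power saving for the matrix coefficients of an observable between Hecke eigenfunctions would also give Corollary~\ref{QUE}. By the triple product formula \cite{Wat}, such a saving is a subconvexity problem, and it is open. We prove a power saving for a different quantity, namely the mass of the trajectories that fail to equidistribute in logarithmic time. For a real $f\in C^\infty(X)$, set
$$\bar f_T(x)=\frac1T\int_0^Tf(xa(t))\,dt,\qquad\Lambda(f)=\lim_{T\to\infty}\frac1T\log\int_Xe^{T\bar f_T}\,d\vol.$$

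\begin{Theorem}\label{LD}
For every $\epsilon>0$ there is a $\kappa>0$, depending only on $\epsilon$, with the following property. For every real $f\in C^\infty(X)$ there is a constant $C=C(f,\epsilon)$ such that
$$\mu_\Phi\{x\in X:\bar f_T(x)\geq\Lambda(f)+\epsilon\}\leq Ce^{-\kappa T}$$
for all $T\geq1$ and all Hecke eigenfunctions $\Phi\in L^2(X)$ of norm $1$.
\end{Theorem}

Nothing is assumed here about the Laplace eigenvalue or the weight of $\Phi$. Since $\Lambda(sf)=s\int f\,d\vol+o(s)$ as $s\to0$, the theorem also gives an exponential bound for any fixed deviation of $\bar f_T$ from $\int f\,d\vol$. Theorem~\ref{main} follows by taking $T$ to be a large multiple of $\log d(\phi)$.

The idea of the proof is as follows. Suppose that $\Phi$ has substantial mass on a set $E$ of atypical trajectories. By amplification, many points of $E$ are then the origin of a large number of paths in the Hecke graph that stay inside $E$. Hecke correspondences commute with the action of $G$, so moving the origin along an unstable horocycle moves all of these paths with it. We show that keeping so many trajectories atypical at once confines the origin to a subset of the horocycle of dimension about $5/7$. A second, much longer amplifier shows that sets of this dimension carry very little mass. Both steps rest on one estimate for sums of Hecke operators on small sets, Lemma~\ref{expansion}.

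Several of the ingredients are borrowed. The use of Hecke operators to bound the mass of small sets goes back to \cite{RS, BoL}, and the correlation $\langle K(\Phi1_E),\Phi1_E\rangle$ is the one studied in \cite{BL}. The use of $T_{p^2}$ when the eigenvalue of $T_p$ is small is as in \cite{IS}. Comparing Hecke neighbours along horocycles is central to \cite{Lin}, and has an antecedent in the work of Host \cite{Host}. Lemma~\ref{variance} uses the spectral gap in the manner of \cite{Ven, LM}. Lemma~\ref{exceptional} combines Linnik's use of the large sieve, as in \cite{DK}, with a device of Iwaniec \cite{Iw}.

We do not prove the QUE Conjecture for $M$. The best known bound on multiplicities is $m(r)=O(r/\log r)$ \cite{Ber}, and our $\delta$ tends to $0$ with $\epsilon$. We also do not treat non-compact surfaces, where Eisenstein series obstruct the proof of Lemma~\ref{expansion}.

\section{Hecke Eigenspaces and Microlocal Lifts}

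Implied constants, and the meaning of ``large'', may always depend on $\Gamma$. Indices of Hecke operators are always prime to $\fd$. The letter $\nu$ denotes an arbitrarily small positive number, on which implied constants may also depend.

\subsection{The Geodesic Flow}
Set
$$a(t)=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad u(s)=\begin{pmatrix}1&0\\s&1\end{pmatrix},$$
so that $u(s)a(t)=a(t)u(e^ts)$. Fix a left-invariant Riemannian metric on $G$ for which $\|\Ad a(t)\|=e^{|t|}$. Let $G(\rho)$ be the open ball of radius $\rho$ about the identity, and write $F^\rho=F\,G(\rho)$ for $F\subset X$. We will often use the inclusion
$$g^{-1}G(\rho)g\subset G(\|\Ad g^{-1}\|\rho).$$

The number $1+\Lambda(f)$ is the topological pressure of $f$, and $\vol$ is the unique measure of maximal entropy \cite{BR}. Entropy is upper semicontinuous for the geodesic flow, so it is the Legendre transform of the pressure (see \cite[Theorem 9.12]{Wal}). Thus every invariant probability measure $\mu$ satisfies
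\begin{equation}\label{duality}
1-h(\mu)=\sup_{f}\Big(\int f\,d\mu-\Lambda(f)\Big),
\end{equation}
where $f$ runs over the real smooth functions on $X$.

\subsection{Arithmetic Input}
The operators $T_n$ are self-adjoint, preserve non-negative functions, commute with right translations, and satisfy
\begin{equation}\label{Hecke relation}
T_mT_n=\sum_{e\mid(m,n)}T_{mn/e^2}.
\end{equation}
Write $L^2(X)=\bigoplus_\pi V_\pi$ for the decomposition into joint eigenspaces. Let $\lambda_\pi(n)\in\R$ be the eigenvalue of $T_n$ on $V_\pi$, and let $\psi_\pi$ be the projection of $\psi$ to $V_\pi$. Each $V_\pi$ is $G$-invariant. For a prime $p$ we have
$$|\lambda_\pi(p)|\leq p^{1/2}+p^{-1/2},\qquad\lambda_\pi(p^2)=\lambda_\pi(p)^2-1.$$

One eigenspace, denoted $\pi=\mathbf1$, consists of the constants, and has $\lambda_{\mathbf 1}(n)=n^{-1/2}\sum_{e\mid n}e$. By the Jacquet--Langlands correspondence \cite{JL} and strong multiplicity one, the others correspond to distinct cuspidal representations $\pi$ of $\PGL_2$ over $\Q$, of squarefree conductor $\fd>1$. The Casimir operator $\Omega$, normalized to agree with $\Delta$ on $M$, acts on $V_\pi$ by a scalar $-(\frac14+t_\pi^2)$, with $t_\pi$ real or imaginary. We put $\|\pi\|=1+|t_\pi|$.

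We need three known results.

\smallskip
{\em The convexity bound} (see \cite{Iw, Mol}). For $\pi\neq\mathbf1$, the series $L_\pi(s)=\sum_{(n,\fd)=1}\lambda_\pi(n)n^{-s}$ extends to an entire function, and
\begin{equation}\label{convexity}
|L_\pi(s)|\lesssim(\|\pi\|+|s|)^{1/2}\qquad\text{for }\operatorname{Re}s\geq\tfrac12+\nu.
\end{equation}

\smallskip
{\em The Kim--Sarnak bounds} \cite{KS}. For $\pi\neq\mathbf1$ we have
\begin{equation}\label{KimSarnak}
|\lambda_\pi(p)|\leq2p^{7/64},
\end{equation}
and the nonzero Laplace eigenvalues of $M$ are at least $\frac14-(\frac7{64})^2$. By \cite{Rat}, the horocycle flow therefore mixes with any exponent less than $25/32$. In particular there is an absolute integer $\ell\geq1$ such that, for real $\chi\in C^\infty(X)$ of mean zero,
\begin{equation}\label{mixing}
\Big|\int_X\chi(xu(s))\chi(x)\,d\vol(x)\Big|\lesssim(1+|s|)^{-7/9}\|\chi\|_{C^\ell}^2.
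\end{equation}

\smallskip
{\em The large sieve for symmetric squares.} Let $Y\geq1$ and $Z\geq Y^{40}$, and let $c_n$ be supported on squarefree $n\leq Z$ prime to $\fd$. Then
\begin{equation}\label{sieve}
\sum_{\pi\neq\mathbf1,\ \|\pi\|\leq Y}\Big|\sum_nc_n\lambda_\pi(n^2)\Big|^2\lesssim Z^{1+\nu}\sum_n|c_n|^2.
\end{equation}
This is a case of \cite[Theorem 1.1]{TZ}. That theorem and the first remark after it give a large sieve inequality, with constant $(ZC)^\nu(Z+C^{18})$, for the cuspidal representations of $\GL_3$ of analytic conductor at most $C$. To apply it, note that $\pi$ has a Steinberg component and so is not dihedral. Hence $\Sym^2\pi$ is cuspidal \cite{GJ}. Its analytic conductor is $O(\|\pi\|^2)$, and its coefficient at a squarefree $n$ prime to $\fd$ is $\lambda_\pi(n^2)$. Finally, $\Sym^2\pi$ determines $\pi$ up to a quadratic twist \cite[Theorem 4.1.2]{Ram}, and no nontrivial quadratic twist of $\pi$ has squarefree conductor. So the representations $\Sym^2\pi$ are distinct.

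\subsection{Invariance of the Lifts for Logarithmic Times}\label{lifts}
We use the lift of Wolpert \cite{Wol}, in the form given in \cite[\S2]{BL}. Regard the matrices
$$H=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad X^+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad X^-=\begin{pmatrix}0&0\\1&0\end{pmatrix}$$
as differential operators on $X$, and put $E^\pm=H\pm\frac i2(X^++X^-)$. Then $\Omega=H^2+\frac12(X^+X^-+X^-X^+)$. For a Laplace eigenfunction $\phi$ of parameter $t>0$, define $\phi_0=\phi$ and
$$E^\pm\phi_{2n}=(it+\tfrac12\pm n)\phi_{2n\pm2}.$$
The $\phi_{2n}$ all have the same norm, and $(X^+-X^-)\phi_{2n}=2in\phi_{2n}$.

Let $r\geq2$ and $0\leq\omega\leq1$. Extend the maps $\phi\mapsto\phi_{2n}$ linearly to $S_\omega(r)$, and set
$$\Phi=\frac1{\sqrt{2\lfloor\sqrt r\rfloor+1}}\sum_{|n|\leq\sqrt r}\phi_{2n}.$$
The map $\phi\mapsto\Phi$ is an isometry, commutes with the $T_n$, and intertwines $\Delta$ with $\Omega$. The microlocal lift of a unit vector $\phi$ is $\mu_\Phi$. By \cite[\S2]{BL}, it agrees as $r\to\infty$ with the usual pseudodifferential lift, and its projection to $M$ is asymptotic to $|\phi|^2$ times the area measure.

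\begin{Lemma}\label{invariance}
Let $\phi\in S_\omega(r)$ be a unit vector. For $f\in C^\infty(X)$ and $T\geq1$,
$$\Big|\int\bar f_T\,d\mu_\Phi-\int f\,d\mu_\Phi\Big|\lesssim_f\omega T+r^{-1/4}e^{2T}.$$
\end{Lemma}

\begin{proof}
In $(E^\pm-ir)\Phi$, the two ends of the sum contribute $O(r^{3/4})$ in norm, and the other terms contribute $O(r^{1/2})$. Also $\|(X^+-X^-)\Phi\|\lesssim r^{1/2}$. Hence
$$\|(H-ir)\Phi\|+\|X^+\Phi\|+\|X^-\Phi\|\lesssim r^{3/4}.$$
Take the inner product with $\Phi$ in the identity
$$\Omega(f\Phi)-f\Omega\Phi=2(Hf)H\Phi+(X^+f)X^-\Phi+(X^-f)X^+\Phi+(\Omega f)\Phi.$$
Since $\Omega$ is symmetric and $\|(\Omega+\frac14+r^2)\Phi\|\lesssim r\omega$, the left side gives $O(r\omega\|f\|_\infty)$. Dividing by $r$, we get
$$\Big|\int Hf\,d\mu_\Phi\Big|\lesssim\omega\|f\|_\infty+r^{-1/4}\|f\|_{C^2}.$$
Apply this to $f(\cdot\,a(t))$, whose $C^2$ norm is $O_f(e^{2t})$, and integrate in $t$.
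\end{proof}

\section{The Expansion Lemma}

An amplifier has signs that depend on the eigenfunction being amplified. When we test it against a non-negative function, we can discard the signs and complete the sum. The completed sum then has cancellation on every eigenspace other than the constants.

\subsection{A Positive Kernel}
Fix a smooth $W:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For $Q\geq2$, put
$$K_Q=\sum_nW(n/N)\,n^{-1/2}\,T_n,\qquad N=Q^{1.05}.$$

\begin{Definition}
A Borel set $F\subset X$ is {\bf $Q$-thin} if $\vol(F^{2/Q})\leq Q^{-0.55}$.
\end{Definition}

\begin{Lemma}\label{expansion}
Let $Q$ be large, let $F$ be $Q$-thin, and put $F'=F^{1/Q}$. Then the operator $1_{F'}K_Q1_{F'}$ on $L^2(X)$ has norm at most $Q^{0.501}$.
\end{Lemma}

For the proof we need to remove high frequencies from a non-negative function without decreasing its Hecke correlations.

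\begin{Lemma}\label{smoothing}
Let $Q\geq2$, and let $\psi\geq0$ be a unit vector vanishing outside a set $F$. There is a unit vector $\theta\geq0$, vanishing outside $F^{1/Q}$, such that
$$\langle T_n\psi,\psi\rangle\leq\langle T_n\theta,\theta\rangle\ \text{ for all }n,\qquad\sum_\pi\|\pi\|^2\|\theta_\pi\|^2\lesssim Q^2.$$
\end{Lemma}

\begin{proof}
Choose a smooth $\xi\geq0$ supported in $G(1/Q)$, with $\|\xi\|_{L^2(G)}=1$ and with first derivatives of $L^2$ norm $O(Q)$. Set
$$\theta(x)=\Big(\int_G\xi(g)^2\psi(xg)^2\,dg\Big)^{1/2}.$$
This is a unit vector with the required support. Since $T_n$ commutes with right translations,
$$\langle T_n\psi,\psi\rangle=\int_X\frac1{\sqrt n}\sum_\alpha\int_G\xi(g)^2\psi(\alpha xg)\psi(xg)\,dg\,d\vol(x).$$
By Cauchy--Schwarz in $g$, this is at most $\langle T_n\theta,\theta\rangle$.

For $h\in G$, the triangle inequality in $L^2(G)$ gives
$$|\theta(xh)-\theta(x)|^2\leq\int_G|\xi(h^{-1}g)-\xi(g)|^2\psi(xg)^2\,dg.$$
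Integrating over $x$, we find that $\|\theta(\cdot\,h)-\theta\|\lesssim Q\dist(h,1)$. So $H\theta$ and $X^\pm\theta$ lie in $L^2(X)$ and have norm $O(Q)$. These derivatives commute with the projections to the $V_\pi$, and integration by parts gives
$$|\tfrac14+t_\pi^2|\,\|\theta_\pi\|^2\leq\|H\theta_\pi\|^2+\|X^+\theta_\pi\|\,\|X^-\theta_\pi\|.$$
Summing over $\pi$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{expansion}]
The eigenvalue of $K_Q$ on the constants is $O(N)$. Let $\widetilde W$ be the Mellin transform of $W$. For $\pi\neq\mathbf1$, the eigenvalue of $K_Q$ on $V_\pi$ is
$$\frac1{2\pi i}\int_{\operatorname{Re}s=\nu}L_\pi(\tfrac12+s)\widetilde W(s)N^s\,ds=O(N^\nu\|\pi\|^{1/2}),$$
by \eqref{convexity}.

The operator $1_{F'}K_Q1_{F'}$ is self-adjoint and preserves non-negative functions. Its norm is therefore the supremum of $\langle K_Q\psi,\psi\rangle$ over unit vectors $\psi\geq0$ vanishing outside $F'$. Given such a $\psi$, take $\theta$ from Lemma~\ref{smoothing}. Then $\|\theta_{\mathbf1}\|^2\leq\vol(F^{2/Q})\leq Q^{-0.55}$, and by H\"older's inequality
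$$\langle K_Q\psi,\psi\rangle\leq\langle K_Q\theta,\theta\rangle\lesssim NQ^{-0.55}+N^\nu\Big(\sum_\pi\|\pi\|^2\|\theta_\pi\|^2\Big)^{1/4}\lesssim N^\nu Q^{1/2}.\qedhere$$
\end{proof}

\subsection{Hecke Paths}
Taking a high power of $K_Q$ turns Lemma~\ref{expansion} into a pointwise bound. Fix representatives for the cosets $\cO(1)\backslash\cO(n)$, so that
$$K_Qf(\Gamma g)=\sum_\alpha w(\alpha)f(\Gamma\alpha g)$$
is a finite sum with weights $w(\alpha)\geq0$. A {\bf path} is a sequence $(\alpha_1,\ldots,\alpha_{400})$ of representatives, and its {\bf weight} is $\prod_jw(\alpha_j)$. Its {\bf vertices from $g\in G$} are the points $\Gamma\alpha_j\cdots\alpha_1g$ for $0\leq j\leq400$. Replacing $g$ by $gh$ translates every vertex by $h$.

For $Q$ large, the total weight of all paths is at most $Q^{440}$. The total weight of those whose vertices from $g$ all lie in $F$ is $Z_F(\Gamma g)$, where
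$$Z_F=(1_FK_Q1_F)^{400}\,1.$$

\begin{Lemma}\label{few paths}
If $Q$ is large and $F$ is $Q$-thin, then $Z_F(x)\leq Q^{203.5}$ for every $x\in X$.
\end{Lemma}

\begin{proof}
Let $F'=F^{1/Q}$. For $h\in G(1/Q)$ we have $Z_{F'}(xh)\geq Z_F(x)$. Hence, by Lemma~\ref{expansion},
$$Q^{-3}Z_F(x)\lesssim\int_XZ_{F'}\,d\vol\leq Q^{0.501\cdot400}=Q^{200.4}.\qedhere$$
\end{proof}

\subsection{Amplification}
Completing the sum is efficient only if the amplifier already involves most integers. For $P>\fd$, let $\cP$ be the set of primes in $(P,2P]$.

\begin{Definition}
We call $\pi$ {\bf $P$-ample} if $\sum_{p\in\cP}|\lambda_\pi(p)|\geq P^{0.999}$.
\end{Definition}

Note that $\mathbf1$ is $P$-ample for large $P$. Eigenspaces that are not ample are dealt with in Section~\ref{general}.

\begin{Lemma}\label{amplification}
Let $P^{10^4}\leq Q\leq P^A$, with $P$ large in terms of $A$. Let $\pi$ be $P$-ample, let $\Phi\in V_\pi$ be a unit vector, and let $E\subset X$ be a Borel set. Then $\psi=|\Phi|1_E$ satisfies
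\begin{equation}\label{correlation}
\langle K_Q\psi,\psi\rangle\geq Q^{0.52}\mu_\Phi(E)^2.
\end{equation}
If $E$ is $Q$-thin, then $\mu_\Phi(E)\leq Q^{-0.019}$.
\end{Lemma}

\begin{proof}
Let $j\leq A$ be the largest integer with $(2P)^j\leq\sqrt N$. Restrict to products of $j$ distinct primes of $\cP$, and use $|\lambda_\pi(p)|\leq2\sqrt P$. This gives
$$\Xi:=\sum_{n\leq\sqrt N}|\lambda_\pi(n)|\geq\frac{(P^{0.999}-2j\sqrt P)^j}{j!}\gtrsim_A\Big(\frac{\sqrt N}P\Big)^{0.999}.$$
Since $\sqrt N/P\geq Q^{0.5249}$, it follows that $\Xi\geq Q^{0.524}$.

The self-adjoint operator $\mathcal A=\sum_{n\leq\sqrt N}\sgn(\lambda_\pi(n))T_n$ acts on $\Phi$ by $\Xi$. Therefore
\begin{equation}\label{amplifier}
\Xi\,\mu_\Phi(E)=\langle\Phi,\mathcal A(\Phi1_E)\rangle\leq\Big\|\sum_{n\leq\sqrt N}T_n\psi\Big\|.
\end{equation}
By \eqref{Hecke relation}, $(\sum_{n\leq\sqrt N}T_n)^2=\sum_{l\leq N}c(l)T_l$, where $c(l)$ is at most the number of triples $(e,m,n)$ with $mn=l$ and $e^2l\leq N$. The divisor bound gives $0\leq c(l)\leq Q^{0.526}l^{-1/2}$. Squaring \eqref{amplifier}, we obtain
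$$Q^{1.048}\mu_\Phi(E)^2\leq Q^{0.526}\langle K_Q\psi,\psi\rangle,$$
which proves \eqref{correlation}. If $E$ is $Q$-thin, the left side of \eqref{correlation} is at most $Q^{0.501}\mu_\Phi(E)$ by Lemma~\ref{expansion}.
\end{proof}

\section{Hecke Paths along Horocycles}

We now show that a trajectory is unlikely to return to a small set many times in succession. The set is only assumed to save a small power of the scale, so it may be far from thin.

With $\ell$ as in \eqref{mixing}, define the absolute constants
$$q=2000(\ell+1),\qquad\gamma=2/q.$$
Throughout this section, $0<\eta\leq10^{-3}$, and $L\geq10^6/\eta$ is an even integer. The integer $R$ is large in terms of $\eta$ and $L$. We put
$$b=a(\log R),\qquad Q=R^{1+2\gamma},\qquad U=\{u(s):|s|\leq1\},$$
and paths are those of $K_Q$. We are given a Borel set $B\subset X$ with
\begin{equation}\label{small}
\vol\big((BU)^{3R^{-\gamma}}\big)\leq R^{-\eta},
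\end{equation}
and we consider
$$E=\{x\in X:xb^i\in B\text{ for }i=1,\ldots,L\}.$$

\begin{Proposition}\label{returns}
Let $P^{10^4}\leq R\leq P^A$, with $P$ large in terms of $A$, $\eta$ and $L$. If $\pi$ is $P$-ample and $\Phi\in V_\pi$ is a unit vector, then $\mu_\Phi(E)\leq R^{-0.01}$.
\end{Proposition}

The proof uses two geometric lemmas, neither of which involves $\Phi$. Write $\widetilde B=B^{1/R}$. The first lemma produces thin sets from $B$.

\begin{Lemma}\label{variance}
Let $\Sigma\subset\{0,\ldots,R-1\}$ have at least $R^{5/7}$ elements. Then
$$F_\Sigma=\big\{z\in X:\#\{m\in\Sigma:zbu(m)\in\widetilde BU\}\geq R^{-\eta/2}|\Sigma|\big\}$$
is $Q$-thin.
\end{Lemma}

\begin{proof}
By smoothing the indicator function of $(BU)^{2R^{-\gamma}}$, we get a function $\chi:X\to[0,1]$ that equals $1$ on $(BU)^{R^{-\gamma}}$, vanishes outside $(BU)^{3R^{-\gamma}}$, and has $\|\chi\|_{C^\ell}\lesssim R^{\ell\gamma}$. Set
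$$\Psi(z)=\frac1{|\Sigma|}\sum_{m\in\Sigma}\chi(zbu(m)).$$
By \eqref{small}, the mean of $\Psi$ is at most $R^{-\eta}$. By \eqref{mixing}, its variance is
$$\lesssim\frac{R^{2\ell\gamma}}{|\Sigma|^2}\sum_{m,m'\in\Sigma}(1+|m-m'|)^{-7/9}\lesssim R^{2\ell\gamma}|\Sigma|^{-7/9}\leq R^{2\ell\gamma-5/9}.$$

Since $bu(m)=u(m/R)b$, conjugation by this element expands distances by $O(R)$. Thus if $zbu(m)\in\widetilde BU$ and $h\in G(2/Q)$, then $zhbu(m)$ lies within $O(R^{-2\gamma})$ of $BU$, and $\chi$ equals $1$ there. Hence $\Psi\geq R^{-\eta/2}$ on $F_\Sigma^{2/Q}$. Chebyshev's inequality gives
$$\vol(F_\Sigma^{2/Q})\lesssim R^{\eta+2\ell\gamma-5/9}.$$
This volume is less than $Q^{-0.55}$ for large $R$, because $\eta+2\ell\gamma+1.1\gamma\leq0.003<\frac59-0.55$.
\end{proof}

The second lemma says that few points have many paths inside $E$.

\begin{Lemma}\label{rich}
Let $E^*=\{x\in X:Z_E(x)\geq\frac12Q^{204}\}$ and $Q_1=R^{L/2+2}$. Then $E^*b^{L/2}$ is $Q_1$-thin.
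\end{Lemma}

\begin{proof}
Define $\widetilde E$ and $\widetilde E^*$ in the same way as $E$ and $E^*$, with $\widetilde B$ in place of $B$. Let $h\in G(2/Q_1)$. Then $b^{L/2-i}hb^{i-L/2}\in G(1/R)$ for $1\leq i\leq L$. So right translation by $b^{L/2}hb^{-L/2}$ maps $E$ into $\widetilde E$, and hence maps $E^*$ into $\widetilde E^*$. This shows that
$$(E^*b^{L/2})^{2/Q_1}\subset\widetilde E^*b^{L/2}.$$
Since $\vol$ is $G$-invariant and $R^{-0.28L}\leq Q_1^{-0.55}$, it suffices to prove that for every $g\in G$
\begin{equation}\label{leaf}
\operatorname{Leb}\{s\in[0,1):\Gamma gu(s)\in\widetilde E^*\}\leq R^{-0.28L}.
\end{equation}

Fix $g$. For $0\leq i\leq L$, divide $[0,1)$ into $R^i$ equal half-open intervals, the intervals of level $i$. For such an interval $I$, let $\mathcal W(I)$ be the set of paths with the following property: for some $s\in I$, all vertices of the path from $gu(s)$ lie in $\widetilde E$. Let $Z(I)$ be the total weight of $\mathcal W(I)$. If $I'\subset I$, then $\mathcal W(I')\subset\mathcal W(I)$.

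Call $I$ {\em alive} if $Z(I)\geq\frac12Q^{204}$. Call a child $I'$ of $I$ {\em heavy} if $Z(I')\geq R^{-\eta/4}Z(I)$, and {\em light} otherwise. We claim that an alive interval of level $i<L$ has fewer than $R^{5/7}$ heavy children.

Let $s_0$ be the left endpoint of such an interval $I$. Its children are
$$I_m=s_0+R^{-i-1}[m,m+1),\qquad0\leq m<R.$$
Put $g'=gu(s_0)b^i$. For $s\in I_m$ we have $gu(s)b^{i+1}=g'bu(m+s')$ with $0\leq s'<1$. Since $\widetilde Eb^{i+1}\subset\widetilde B$, every vertex $z$ from $g'$ of a path in $\mathcal W(I_m)$ satisfies
\begin{equation}\label{vertex}
zbu(m)\in\widetilde BU.
\end{equation}

Let $\Sigma$ be the set of $m$ for which $I_m$ is heavy, and suppose that $|\Sigma|\geq R^{5/7}$. We have
$$\sum_{m\in\Sigma}Z(I_m)\geq R^{-\eta/4}|\Sigma|Z(I).$$
The paths that lie in fewer than $R^{-\eta/2}|\Sigma|$ of the sets $\mathcal W(I_m)$, $m\in\Sigma$, contribute at most $R^{-\eta/2}|\Sigma|Z(I)$ to this sum. The remaining paths therefore have total weight at least $(R^{-\eta/4}-R^{-\eta/2})Z(I)$. By \eqref{vertex}, all their vertices from $g'$ lie in $F_\Sigma$. Hence
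$$Z_{F_\Sigma}(\Gamma g')\geq\tfrac12(R^{-\eta/4}-R^{-\eta/2})Q^{204}>Q^{203.5}.$$
This contradicts Lemmas~\ref{few paths} and \ref{variance}, and proves the claim.

The set in \eqref{leaf} is covered by the alive intervals of level $L$. Consider the chain of ancestors of one of these. All of them are alive, and $Z$ is non-increasing along the chain, starting from a value at most $Q^{440}$. If the chain has $l$ light steps, then
$$R^{\eta l/4}\leq2Q^{236}\leq R^{250},$$
so that $l\leq1000/\eta\leq L/1000$. There are at most $2^L$ choices for the positions of the light steps. There are at most $R$ choices at a light step, and at most $R^{5/7}$ at a heavy one. The measure in \eqref{leaf} is thus at most
$$2^L\,R^{L/1000}\,R^{5L/7}\,R^{-L}\leq R^{-0.28L}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{returns}]
Suppose that $\mu_\Phi(E)>R^{-0.01}$. Put $\psi=|\Phi|1_E$ and $K=1_EK_Q1_E$, so that $\|\psi\|^2=\mu_\Phi(E)$. By \eqref{correlation}, $\langle K\psi,\psi\rangle\geq Q^{0.51}\|\psi\|^2$. Since $K$ is self-adjoint, Jensen's inequality gives
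$$\langle K^{400}\psi,\psi\rangle\geq Q^{204}\mu_\Phi(E).$$
For an upper bound, apply $\psi(x)\psi(y)\leq\frac12(\psi(x)^2+\psi(y)^2)$ to the two ends of each path, and use the symmetry of $K$:
$$\langle K^{400}\psi,\psi\rangle\leq\int_X\psi^2Z_E\,d\vol\leq\tfrac12Q^{204}\mu_\Phi(E)+Q^{440}\mu_\Phi(E^*).$$
It follows that $\mu_\Phi(E^*)\geq Q^{-237}$.

On the other hand, $\Phi'=\Phi(\cdot\,b^{-L/2})$ is also a unit vector in $V_\pi$. Apply Lemma~\ref{amplification} to $\Phi'$, with $Q_1$ in place of $Q$ and $AL$ in place of $A$. By Lemma~\ref{rich},
$$\mu_\Phi(E^*)=\mu_{\Phi'}(E^*b^{L/2})\leq Q_1^{-0.019}\leq R^{-0.009L}.$$
Since $L\geq10^9$, the two bounds are incompatible.
\end{proof}

\section{Proof of Theorem~\ref{LD}}

Fix $0<\epsilon\leq1$ and $f$. After subtracting a constant from $f$, we may assume that $\Lambda(f)=0$. Write
$$E_T(\epsilon)=\{x\in X:\bar f_T(x)\geq\epsilon\}.$$
We will bound $\mu_\Phi(E_T(2\epsilon))$. We may assume that $T$ is large in terms of $f$ and $\epsilon$.

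The function $T\bar f_T$ varies by $O_f(1)$ on balls of radius $e^{-T}$, and these balls have volume $\gtrsim e^{-3T}$. As $\int e^{T\bar f_T}d\vol=e^{o(T)}$, we have for large $T$
\begin{equation}\label{regularity}
\max_X\bar f_T\leq4,\qquad E_T(2\epsilon)^{e^{-T}}\subset E_T(\epsilon).
\end{equation}

Put $\eta=\epsilon/(3q)$, and let $L$ be the least even integer with $L\geq10^6/\eta$. Let $n_0$ be the least integer such that
$$4\Big(1-\frac1{qL}\Big)^{n_0}\leq\frac\epsilon4.$$
Finally, set
$$\kappa_0=10^{-5}(qL)^{-n_0},\qquad P=e^{\kappa_0T/10}.$$
The numbers $\eta$, $L$, $n_0$ and $\kappa_0$ depend only on $\epsilon$.

\subsection{Ample Eigenspaces}
Proposition~\ref{returns} finds one subinterval, in any long time interval, on which the average of $f$ is small. By applying it at $n_0$ scales we cover nearly all of $[0,T]$ with such subintervals.

\begin{Lemma}\label{ample LD}
If $\pi$ is $P$-ample and $\Phi\in V_\pi$ is a unit vector, then $\mu_\Phi(E_T(\epsilon))\leq e^{-\kappa_0T}$.
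\end{Lemma}

\begin{proof}
For a large integer $R$, put $\sigma=(\log R)/q$ and
$$B_R=\Big\{x\in X:\int_{-\sigma}^0f(xa(t))\,dt\geq\tfrac12\epsilon\sigma\Big\}.$$
We first check \eqref{small}. Let $y=xu(s)h$, with $x\in B_R$, $|s|\leq1$ and $h\in G(3R^{-\gamma})$. Since $R^{-\gamma}=e^{-2\sigma}$, the points $xa(t)$ and $ya(t)$ are at distance $O(e^t+e^{-\sigma})$ for $-\sigma\leq t\leq0$. Hence
$$\sigma\bar f_\sigma(ya(-\sigma))\geq\tfrac12\epsilon\sigma-O_f(1).$$
As $\Lambda(f)=0$, Markov's inequality shows that such points $y$ have total volume at most $e^{-\epsilon\sigma/3}=R^{-\eta}$, once $R$ is large. So $B_R$ satisfies \eqref{small}.

Now let
$$R_*=\big\lfloor\exp\big(qT/(qL)^{n_0}\big)\big\rfloor,\qquad T'=q^{-1}(qL)^{n_0}\log R_*.$$
For large $T$ we have $T-1\leq T'\leq T$ and $\log R_*\geq10^5\kappa_0T$. For $0\leq i\leq n_0$, divide $[0,T']$ into $(qL)^i$ equal intervals, the intervals of generation $i$. For $i<n_0$, such an interval has the form
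$$[t_0,\,t_0+L\log R_i],\qquad R_i=R_*^{(qL)^{n_0-1-i}},$$
and it has $qL$ children, each of length $(\log R_i)/q$. Note that $P^{10^4}\leq R_i\leq e^T=P^{10/\kappa_0}$.

Call an interval {\em good for $x$} if the average of $f(xa(t))$ over it is less than $\epsilon/2$. If no child of $[t_0,t_0+L\log R_i]$ is good for $x$, then
$$xa(t_0+j\log R_i)\in B_{R_i}\qquad\text{for }j=1,\ldots,L.$$
By Proposition~\ref{returns}, applied to $\Phi(\cdot\,a(-t_0))$, the set of such $x$ has $\mu_\Phi$-measure at most $R_*^{-0.01}$. Thus for $x$ outside a set of measure at most
$$(qL)^{n_0}R_*^{-0.01}\leq e^{-\kappa_0T},$$
every interval of generation less than $n_0$ has a good child.

Fix such an $x$. Remove one good child from $[0,T']$, then one good child from each of the remaining children, and continue for $n_0$ steps. What is left is a union of intervals of generation $n_0$, of total length $(1-\frac1{qL})^{n_0}T'$. On each of them the average of $f(xa(t))$ is at most $4$, by \eqref{regularity}. Therefore
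$$T\bar f_T(x)\leq\tfrac12\epsilon T+\tfrac14\epsilon T+\|f\|_\infty<\epsilon T,$$
and $x\notin E_T(\epsilon)$.
\end{proof}

\subsection{Arbitrary Eigenspaces}\label{general}
If $\pi$ is not ample, we amplify with the operators $T_{p^2}$. Set
$$\cT=\sum_{p\in\cP}T_{p^2},\qquad s_\pi=\sum_{p\in\cP}\lambda_\pi(p^2),\qquad k=|\cP|\sim P/\log P.$$
For every $\pi$ we have $-k\leq s_\pi\leq P^2$. The next lemma shows that the eigenspaces on which $\cT$ is large and {\em positive} are few in number, and that Lemma~\ref{ample LD} applies to them.

\begin{Lemma}\label{exceptional}
Let $0<\beta\leq0.1$ and $P\leq Y\leq P^A$, with $P$ large in terms of $A$ and $\beta$. There are at most $Y^{100\beta}$ representations $\pi\neq\mathbf1$ with $\|\pi\|\leq Y$ and $s_\pi\geq P^{1-\beta}$. All of them are $P$-ample.
\end{Lemma}

\begin{proof}
Implied constants in this proof may depend on $A$. Let $j$ be the least integer with $P^j\geq Y^{40}$, so that $P^j\leq Y^{41}$ and $j\leq41A$. Let $\mathcal N$ be the set of products of $j$ distinct primes of $\cP$.

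Let $x_p$, $p\in\cP$, be real numbers with sum $s>0$ and with $\sum x_p^2\leq s^2$. We have $|\sum x_p^i|\leq(\sum x_p^2)^{i/2}$ for $i\geq2$. So Newton's identities give
\begin{equation}\label{Newton}
\sum_{n\in\mathcal N}\prod_{p\mid n}x_p=\frac{s^j}{j!}\Big(1+O\Big(s^{-2}\sum_px_p^2\Big)\Big).
\end{equation}

Let $\pi$ be as in the statement, and take $x_p=\lambda_\pi(p^2)$. By \eqref{KimSarnak}, $\sum x_p^2\lesssim P^{23/16}$, whereas $s^2\geq P^{1.8}$. Hence $\sum_{n\in\mathcal N}\lambda_\pi(n^2)\gtrsim P^{(1-\beta)j}$. Apply \eqref{sieve} with $Z=(2P)^j$ and $c_n=1_{\mathcal N}(n)$. It shows that the number of such $\pi$ is
$$\lesssim P^{(2\beta+\nu)j}\leq Y^{82\beta+41\nu},$$
which proves the first assertion.

Next take $x_p=\lambda_\pi(p^2)^2$, so that $x_p\lesssim P^{7/16}$. Suppose that their sum $s$ is at least $P$. Then \eqref{Newton} gives $s^j\lesssim\sum_{n\in\mathcal N}\lambda_\pi(n^2)^2$. The last sum is $O(P^{(1+\nu)j})$, as one sees by taking $c_n=1_{\mathcal N}(n)\lambda_\pi(n^2)$ in \eqref{sieve} and keeping only the term $\pi$. So $s\lesssim P^{1+\nu}$ in all cases, and hence $\sum_p\lambda_\pi(p)^4\lesssim P^{1+\nu}$. Since $\sum_p\lambda_\pi(p)^2=k+s_\pi\geq k$, H\"older's inequality yields
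$$\Big(\sum_{p\in\cP}|\lambda_\pi(p)|\Big)^2\geq\frac{\big(\sum_p\lambda_\pi(p)^2\big)^3}{\sum_p\lambda_\pi(p)^4}\gtrsim P^{2-2\nu}.$$
Thus $\pi$ is $P$-ample.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{LD}]
Let $\Phi\in V_{\pi_0}$ be a unit vector, and put $E=E_T(2\epsilon)$. By Lemma~\ref{ample LD}, we may assume that $\pi_0$ is not $P$-ample. We may also assume that $\mu_\Phi(E)>0$.

All but at most $2P^{0.999}$ primes of $\cP$ then satisfy $|\lambda_{\pi_0}(p)|\leq\frac12$, and for these $|\lambda_{\pi_0}(p^2)|\geq\frac34$. So $\sum_p\sgn(\lambda_{\pi_0}(p^2))T_{p^2}$ acts on $\Phi$ by a scalar that is at least $k/2$. As in \eqref{amplifier}, we get $\frac k2\mu_\Phi(E)\leq\|\cT(|\Phi|1_E)\|$.

Apply Lemma~\ref{smoothing}, with $Q=e^T$, to the unit vector $\mu_\Phi(E)^{-1/2}|\Phi|1_E$. By \eqref{regularity}, the resulting unit vector $\theta\geq0$ vanishes outside $E_T(\epsilon)$. Since $\cT^2$ is a non-negative combination of Hecke operators,
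\begin{equation}\label{lower}
\tfrac14k^2\mu_\Phi(E)\leq\langle\cT^2\theta,\theta\rangle.
\end{equation}

Set $\beta=\kappa_0/400$, $Y=e^{2T}$ and $s_*=P^{1-\beta}$. We show that $\theta$ has very little mass on the eigenspaces with $s_\pi>s_*$. Suppose that $\pi$ is $P$-ample and $\theta_\pi\neq0$, and let $\Phi'=\theta_\pi/\|\theta_\pi\|$. Then Cauchy--Schwarz and Lemma~\ref{ample LD} give
$$\|\theta_\pi\|^2=|\langle\theta,\Phi'\rangle|^2\leq\mu_{\Phi'}(E_T(\epsilon))\leq e^{-\kappa_0T}.$$
This applies to $\pi=\mathbf1$, and to the representations of Lemma~\ref{exceptional}, of which there are at most $Y^{100\beta}=e^{\kappa_0T/2}$. By Lemma~\ref{smoothing}, the representations with $\|\pi\|>Y$ carry total mass $O(e^{-2T})$. Hence
\begin{equation}\label{top}
\sum_{s_\pi>s_*}\|\theta_\pi\|^2\leq(e^{\kappa_0T/2}+1)e^{-\kappa_0T}+O(e^{-2T})\leq P^{-4}.
\end{equation}

The negative eigenvalues of $\cT$ are now controlled by positivity. We have $\langle\cT\theta,\theta\rangle\geq0$, because $\theta\geq0$. Also $s_*<k$ for large $T$. Therefore
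$$\langle\cT^2\theta,\theta\rangle\leq\sum_\pi\big(s_\pi^2+(k-s_*)s_\pi\big)\|\theta_\pi\|^2.$$
If $-k\leq s_\pi\leq s_*$, the expression in parentheses is at most $ks_*$, since $(s_\pi+k)(s_\pi-s_*)\leq0$. For the other $\pi$ it is at most $2P^4$. By \eqref{top}, we conclude that $\langle\cT^2\theta,\theta\rangle\leq ks_*+2$.

Combining this with \eqref{lower} gives $\mu_\Phi(E)\lesssim P^{-\beta}\log P$. The theorem follows, with $2\epsilon$ in place of $\epsilon$ and with $\kappa=\beta\kappa_0/20$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Let $\kappa=\kappa(\epsilon)$ be given by Theorem~\ref{LD}, and take $\delta=\kappa/10$. Write $d_j=d(\phi_j)$, and let $\mu_j=\mu_{\Phi_j}$ be the microlocal lift of $\phi_j$. After passing to a subsequence, we may assume that $\mu_j\to\mu$.

The lift commutes with the Hecke operators. So $\Phi_j=\sum_{i=1}^{d_j}c_{j,i}\Phi_{j,i}$, where the $\Phi_{j,i}$ are orthonormal Hecke eigenfunctions and $\sum_i|c_{j,i}|^2=1$. By Cauchy--Schwarz,
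$$\mu_j\leq\sum_{i=1}^{d_j}\mu_{\Phi_{j,i}}.$$

Let $f$ be real and smooth, with $\Lambda(f)=0$. Fix $\tau\geq1$, and put $\tau_j=\tau+\kappa^{-1}\log d_j$. By Theorem~\ref{LD},
$$\mu_j\{\bar f_{\tau_j}\geq\epsilon\}\leq Cd_je^{-\kappa\tau_j}=Ce^{-\kappa\tau}.$$
Lemma~\ref{invariance} then gives
$$\int f\,d\mu_j\leq\epsilon+C\|f\|_\infty e^{-\kappa\tau}+O_f\big(\omega_j\tau_j+r_j^{-1/4}e^{2\tau_j}\big).$$
By hypothesis, $\omega_j\tau_j\to0$ and $e^{2\tau_j}\leq e^{2\tau}r_j^{1/5}$. Letting first $j\to\infty$ and then $\tau\to\infty$, we obtain $\int f\,d\mu\leq\epsilon$.

Adding a constant to $f$ does not change $\int f\,d\mu-\Lambda(f)$. So this quantity is at most $\epsilon$ for every real smooth $f$, and \eqref{duality} gives $h(\mu)\geq1-\epsilon$. \qed

\end{document}
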